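\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{enumerate}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{notn}[subsection]{Notation}
\newtheorem{cont}[subsection]{Contents}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\DD}{\mathbb D}
\newcommand{\cC}{\mathcal C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title[Mordell--Weil ranks in $p$-adic Lie towers]{Elliptic logarithms and the Mordell--Weil rank of elliptic curves over $p$-adic Lie extensions of function fields}
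\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a non-isotrivial elliptic curve over a function field of characteristic zero has finite rank over every finitely ramified solvable $p$-adic Lie extension, and over the $p$-power division field of every abelian variety. The prime $p$ is arbitrary. For all $p$-adic Lie towers defined over a finitely generated field, we reduce Ellenberg's question on the boundedness of ranks to the unramified Fontaine--Mazur conjecture.
\end{abstract}
\maketitle

\section{Introduction}

Let $p$ be a prime number and let $k$ be an algebraically closed field of characteristic zero. Let $F$ be the function field of a connected smooth projective curve $\cC$ over $k$. By a \emph{Lie tower} over $F$ we mean a Galois extension $F_\infty|F$ which is ramified at only finitely many places and whose Galois group $G$ is a $p$-adic Lie group. We write $\fg$ for the Lie algebra of $G$. Let $E$ be an elliptic curve over $F$ whose $j$-invariant is not in $k$. The Lang--N\'eron theorem says that $E$ has finite rank over each finite layer of the tower. We ask whether these ranks are bounded, that is, whether $E(F_\infty)\otimes\Q$ is finite-dimensional.

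The Lie algebra $\fg$ has finitely many simple quotients (simple Lie algebras are non-abelian by convention). We call such a quotient $\fs$ \emph{ramified} if the Lie algebra of some inertia subgroup of $G$ has non-zero image in $\fs$. We say that $\fs$ is \emph{of abelian type} if there are a finite extension $F'|F$ and an abelian variety $A$ over $F'$ such that the adjoint action of the absolute Galois group of $F'$ on $\fs$ is defined and factors through $\Gal(F'(A[p^\infty])|F')$. The main theorem of this paper is as follows.

\begin{thm}\label{main}
Suppose that every simple quotient of $\fg$ is ramified or of abelian type. Then $E(F_\infty)$ has finite rank. It is finitely generated unless it contains $E[p^\infty]$.
\end{thm}

There is no condition on $p$, on the singular fibres of $E$, or on their position relative to the branch locus. The following cases are immediate.

\begin{cor}\label{cases}
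The conclusion of Theorem \ref{main} holds if
\begin{enumerate}
\item[$(i)$] the group $G$ is solvable; or
\item[$(ii)$] $F_\infty=F(A[p^\infty])$ for an abelian variety $A$ over $F$, or more generally the Lie tower $F_\infty$ is a solvable extension of such a field; or
\item[$(iii)$] the Lie algebras of the inertia subgroups span $\fg$.
\end{enumerate}
\end{cor}

For example, the rank of $E$ over $F(E[p^n])$ is bounded independently of $n$. It remains bounded if we also adjoin the $p^n$-th roots of finitely many fixed functions and the $p^n$-division points of finitely many fixed sections.

We do not settle the remaining towers unconditionally. We show that infinite rank forces the tower to contain an everywhere unramified subtower which is locally trivial in every $p$-adic topology (Theorem \ref{dichotomy}), and for towers defined over a finitely generated field a standard conjecture rules this out. Let $U\subseteq\cC$ be a dense open subset over which the tower is \'etale. We call the tower \emph{arithmetic} if $U$ has a model $U_{k_0}$ over a finitely generated subfield $k_0\subset k$ such that the kernel of $\pi_1(U)\to G$ is normal in $\pi_1(U_{k_0})$. The unramified Fontaine--Mazur conjecture (see \cite{FM}) asserts that a $p$-adic representation of the absolute Galois group of a number field has finite image if it is unramified almost everywhere and finitely ramified at the places above $p$.

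\begin{thm}\label{conditional}
Assume the unramified Fontaine--Mazur conjecture for $p$. Then the conclusion of Theorem \ref{main} holds for every arithmetic Lie tower.
\end{thm}

The rank bounds of Silverman \cite{Si}, Ellenberg \cite{El} and P\'al \cite{Pa} for Galois covers grow linearly with the degree of the cover when the constant field is algebraically closed. In \cite{El} Ellenberg asked whether the rank is in fact bounded in $p$-adic Lie towers. He proved this for certain $\Z_p$-towers, under hypotheses on $p$ and on the Galois action on a Selmer group, and Pacheco \cite{Pc} extended his result to abelian varieties. Earlier Fastenberg \cite{Fa} had treated Kummer towers under a numerical condition on the singular fibres. The strongest result so far is due to Dolce and Tropeano \cite{DT}. They prove that every abelian variety has finite rank, modulo its trace, over the maximal \emph{abelian} extension unramified over $U$. This covers the Lie towers with abelian $\fg$. We know of no earlier result which applies to all $E$ in a tower with non-abelian $\fg$.

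None of our standing hypotheses on $G$, $k$ and $E$ can be dropped. In \cite{DT} there is a finitely ramified pro-$2$ tower over which a non-isotrivial elliptic curve has infinite rank, so it matters that $G$ is a Lie group. In positive characteristic, ranks can be unbounded in Kummer towers \cite{Ul}. Finally, the degeneracy maps $X_0(11p^n)\to X_0(11)$ show that case $(ii)$ of Corollary \ref{cases} fails for constant elliptic curves.

The proof in \cite{DT} uses the Frobenius at primes of good reduction. We work instead over $\C_p$, where the tower is typically very wildly ramified. Suppose that the rank is infinite. Then characters of large order of small open subgroups of $G$ occur in the Mordell--Weil group, and they accumulate in some direction $\xi$ in the dual of $\fg$. On the part of the tower where the direction $\xi$ is ramified, the corresponding sections lie in the formal group of $E$. Because $j$ is not constant, a maximum principle shows that the elliptic logarithms of all such sections are uniformly bounded on a fixed disc. We then study the absolute values of these logarithms. The Noetherian property of the Iwasawa algebra implies that the closure of the set of these values is countable, while ramification implies that it has positive measure. So $\xi$ is unramified for every $p$-adic embedding of the constant field, and we exclude this by $p$-adic Hodge theory.

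The use of Iwasawa modules in this problem goes back to \cite{El}. Our measure of ramification is a limit of logarithmic derivatives, modelled on Coleman's description of Hodge--Tate periods \cite{Cm}. It is an elementary substitute for the geometric Sen operator of Pan \cite{Pan} and Rodr\'iguez Camargo \cite{RC}. Proposition \ref{vanishing} is an analogue of a theorem of Sen \cite{Sen}; see \cite{QY} for related results. Lemma \ref{norms} is in the spirit of the duality of Schneider and Teitelbaum \cite{ST}.

\begin{cont}
Section 2 defines the measure of ramification and describes the tower both where it is positive and when it vanishes. Section 3 contains the maximum principle. In Section 4 we show that directions of rank growth are unramified. The global arguments, and the proofs of the two theorems above, are in Section 5.
\end{cont}

\section{Ramification of Lie towers over $\C_p$}

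\begin{notn}
We call $G$ \emph{small} if it is a uniform pro-$p$ group whose Lie lattice $L$ satisfies $[L,L]\subseteq p^5L$. Every compact $p$-adic Lie group has a small open subgroup. For this and other facts on uniform groups see \cite{DDMS}. In Sections 2--4 we assume that $G$ is small. Put $G_m=\exp(p^mL)$ and let $F_m$ be its fixed field. By the Campbell--Hausdorff formula, $\exp$ induces a group isomorphism
$$p^mL/p^nL\longrightarrow G_m/G_n\qquad(0\le m\le n\le 2m+4).$$
If $I\subseteq L$ is a saturated ideal, then $G/\exp(I)$ is small with Lie lattice $L/I$. We call the fixed field of $\exp(I)$ the \emph{subtower} attached to $L/I$.

Fix roots of unity $\zeta_m\in k$ of order $p^m$ with $\zeta_{m+1}^p=\zeta_m$, and put $L^*=\Hom_{\Z_p}(L,\Z_p)$. For $\xi\in L^*$ and $m\ge1$ define a character of $G_m$ by
$$\chi_{\xi,m}(\exp(p^mY))=\zeta_m^{\xi(Y)}\qquad(Y\in L).$$
These are all the characters of $G_m/G_{2m}$. On $G_{m+1}$ we have $\chi_{\xi,m}=\chi_{\xi,m+1}^{p^2}$. A \emph{$(\xi,m)$-eigenfunction} is an $f\in F_\infty^\times$ such that $\sigma f=\chi_{\xi,m}(\sigma)f$ for all $\sigma\in G_m$. Such functions exist by Hilbert's Theorem 90. For such an $f$ we have $g=f^{p^m}\in F_m$, and
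$$\alpha_m(f)=p^{2m}\,df/f=p^m\,dg/g$$
is a differential of $F_m$.
\end{notn}

\begin{notn}\label{geometry}
In Sections 2--4 we take $k=\C_p$, with $|p|=1/p$, and we regard curves as Berkovich spaces \cite{Be}. Their $\C_p$-rational points are called \emph{classical}; these are dense. Choose a dense affine open $U\subset\cC$ over which the tower is \'etale and which carries a regular function $t$ such that $dt$ vanishes nowhere. Put $S=\cC-U$. Let $U_m\subset\cC_m$ be the covers of $U\subset\cC$ with function field $F_m$. Let $U_\infty$ be the inverse limit of the topological spaces $U_m$. The group $G$ acts on it on the right, so that $(\sigma f)(y)=f(y\sigma)$.

Choose a semistable model of the marked curve $(\cC,S)$. The complement in $U$ of the associated skeleton is a disjoint union of open unit discs (see \cite{BPR}), which we call the \emph{residue discs}. They contain all classical points of $U$. The logarithmic differentials of the model define a continuous metric $\|\cdot\|$ on $\Omega^1_{\cC}(S)$. If $h$ is a coordinate identifying a residue disc with the open unit disc, then $\|dh\|=1$ on this disc. On each $U_m$ we use the pull-back of this metric.

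For a classical $x\in U$ and $r\in p^{\Q}$ with $r<1$, let $D(x,r)$ be the closed disc of radius $r$ about $x$ in its residue disc. Suppose that $U_m$ splits over $D(x,r)$, and let $y$ be a point above $x$. Then $D_m(y,r)\subset U_m$ denotes the component of the preimage of $D(x,r)$ which contains the image of $y$. Finally put
$$\rho_m=p^{-5m/4-4},\qquad\epsilon_m=p^{6-3m/4}.$$
\end{notn}

\begin{lemma}\label{split}
Let $x\in U$ be classical.
\begin{enumerate}
\item[$(i)$] The cover $U_m$ splits over $D(x,\rho_m)$. If it splits over $D(x,r)$, then $U_n$ splits over $D(x,r\rho_{n-m})$ for every $n\ge m$.
\item[$(ii)$] Suppose that $U_m$ splits over $D(x,r)$, where $r\le p^{-4}$. For every $\xi$ and every $y$ above $x$ there is a $(\xi,m)$-eigenfunction with no zeros or poles above $D_m(y,r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A cyclic \'etale cover of $D(x,r)$ of degree dividing $p^4$ is a component of a cover $w^{p^4}=g$, where $g$ is a unit and $g(x)=1$. On $D(x,p^{-5}r)$ we have $|g-1|<p^{-5}$, so the binomial series for $g^{1/p^4}$ converges and the cover splits. Each $G_i/G_{i+4}$ is abelian and killed by $p^4$. Hence if $U_m$ splits over $D(x,r)$, then $U_n$ splits over the disc of radius
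$$rp^{-5\lceil(n-m)/4\rceil}\ge p^{1/4}r\rho_{n-m}.$$
This proves the second claim of $(i)$. The first follows by starting from $U_0=U$ and $r=p^{-1/4}$.

Let $h$ be a coordinate on the residue disc with $h(x)=0$. Since $dt/dh$ is a unit, $t-t(x)$ is a non-zero constant times $h+\sum_{i\ge2}a_ih^i/i$, with $|a_i|\le1$. So $t$ is injective on $D(x,r)$. The order of an eigenfunction at a point depends only on the image of that point in $U_m$. We can therefore remove its zeros and poles above $D_m(y,r)$ by multiplying by powers of functions $t-t(b)$.
\end{proof}

\begin{defn}
We say that $g\in F_\infty^\times$ is \emph{$m$-regular} at $y\in U_\infty$ if the image of $y$ in $U_m$ lies in none of the finitely many discs $D_m(b,\rho_m)$, where $b\in U_\infty$ is a zero or a pole of $g$. This is an open condition on the image of $y$ in $U_m$. It implies $(m+1)$-regularity, and it is preserved by products and quotients. Any two discs $D_m(b,\rho_m)$ are equal or disjoint. So by Lemma \ref{split}, for all $\xi$, $m$ and $y$ there is a $(\xi,m)$-eigenfunction which is $m$-regular at $y$.

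A unit $g$ on a disc of radius $r$ satisfies $\|dg/g\|\le1/r$. Apply this at classical points and use their density. We obtain
\begin{equation}\label{dlog}
\|dg/g\|_y\le1/\rho_m\qquad\text{if $g\in F_m^\times$ is $m$-regular at $y$.}
\end{equation}
\end{defn}

\begin{prop}\label{seminorm}
For every $y\in U_\infty$ there is an ultrametric seminorm $N_y$ on $L^*$ such that
\begin{equation}\label{approx}
\max(N_y(\xi),\epsilon_m)=\max(\|\alpha_m(f)\|_y,\epsilon_m)
\end{equation}
for every $(\xi,m)$-eigenfunction $f$ which is $m$-regular at $y$. Moreover:
\begin{enumerate}
\item[$(i)$] $\max(N_y(\xi),\epsilon_m)$ is a continuous function of the image of $y$ in $U_m$, and it depends only on $\xi$ modulo $p^m$;
\item[$(ii)$] $N_y(\xi)\le p^6$, and $N_{y\sigma}(\xi)=N_y(\sigma\xi)$ for the coadjoint action of $\sigma\in G$;
\item[$(iii)$] if $\xi$ vanishes on a saturated ideal $I$, then $N_y(\xi)$ may be computed in the subtower attached to $L/I$.
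\end{enumerate}
\end{prop}

\begin{proof}
For each $m$ choose a $(\xi,m)$-eigenfunction $f_m$ which is $m$-regular at $y$. The function $g=f_{m+1}^{p^2}/f_m$ lies in $F_{m+1}$, and
\begin{equation}\label{step}
\alpha_{m+1}(f_{m+1})-\alpha_m(f_m)=p^{2m}\,dg/g.
\end{equation}
By \eqref{dlog} the norm of this form at $y$ is at most $p^{-2m}/\rho_{m+1}\le\epsilon_m$. Hence the limit
$$N_y(\xi)=\lim_{m\to\infty}\|\alpha_m(f_m)\|_y$$
exists. It does not depend on the choices, since two sequences can be interlaced, and it satisfies \eqref{approx}. This gives $(i)$. Multiplying eigenfunctions adds the corresponding elements of $L^*$. So $N_y$ is ultrametric, and $N_y(a\xi)=|a|N_y(\xi)$ for $a\in\Z$, hence for $a\in\Z_p$ by $(i)$. The bound in $(ii)$ follows from \eqref{dlog} and \eqref{approx} with $m=1$. The equivariance holds because $\sigma f_m$ is a $(\sigma\xi,m)$-eigenfunction. For $(iii)$, note that an eigenfunction in the subtower which is $m$-regular at the image of $y$ is $m$-regular at $y$.
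\end{proof}

For a character $\chi$ of $G_m$ let $F_\chi$ be the fixed field of its kernel, and let $U_\chi\to U_m$ be the corresponding cover. For $a\ge1$ let
$$\DD_a=\{w:|w-1|<|\zeta_{a+1}-1|\}.$$
This open disc contains the group $\mu_{p^a}$. The next result says that where $N_y(\xi)$ is not too small, a large cyclic group acts by rotations of a disc.

\begin{prop}\label{rotation}
Given $a\ge1$ and $\eta>0$, there is an $m_0$ with the following property. Let $m\ge m_0$, let $\xi\in L^*$ and $\chi=\chi_{\xi,m}$, and let $y\in U_\infty$ be a classical point with $N_y(\xi)\ge\eta$. Then there is a morphism $\beta:\DD_a\to U_\chi$, with image above $D_m(y,\rho_m)$, such that $\beta(\chi(\sigma))$ is the image of $y\sigma$ for every $\sigma\in G_m$ with $\chi(\sigma)\in\mu_{p^a}$.
\end{prop}

\begin{proof}
We may assume that $\epsilon_m<\eta$. Let $f$ be a $(\xi,m)$-eigenfunction which is $m$-regular at $y$, normalised by $f(y)=1$. Then $g=f^{p^m}$ is a unit on $D=D_m(y,\rho_m)$. In a coordinate $h$ centred at $y$ we can write $g=1+\sum_{i\ge1}a_ih^i$ with $|a_i|\rho_m^i<1$. By \eqref{approx},
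$$|a_1|=p^m\|\alpha_m(f)\|_y\ge p^m\eta.$$
If $0<|h|<|a_1|\rho_m^2$ and $i\ge2$, then $|a_ih^i|\le|h|^2/\rho_m^2<|a_1h|$. So $g$ maps the disc $|h|<|a_1|\rho_m^2$ isomorphically onto the open disc about $1$ of radius
$$|a_1|^2\rho_m^2\ge\eta^2p^{-m/2-8}.$$
Since $|\binom{p^m}{i}|\le ip^{-m}$ for $i\geq1$, we have $|w^{p^m}-1|\le C_ap^{-m}$ on $\DD_a$, where $C_a$ depends only on $a$. Thus for $m$ large in terms of $a$ and $\eta$, the formula $w\mapsto(g^{-1}(w^{p^m}),w)$ defines a morphism from $\DD_a$ to the cover $w^{p^m}=g$ of $D$. The function $f$ identifies the preimage of $D$ in $U_\chi$ with an open and closed subspace of this cover. Under this identification $y\sigma$ becomes the point $h=0$, $w=\chi(\sigma)$. As $\DD_a$ is connected and $1$ maps to $y$, our morphism lands in $U_\chi$.
\end{proof}

\begin{prop}\label{vanishing}
Suppose that $N_y(\xi)=0$ for all $y$ and $\xi$. Then $F_\infty|F$ is everywhere unramified, and every classical $x\in U$ is the centre of a disc over which all the $U_m$ split.
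\end{prop}

\begin{proof}
Suppose that an inertia group above $b\in S$ is non-trivial. It is topologically generated by some $\exp(p^nY)$ with $Y\in L-pL$. Choose $\xi$ with $\xi(Y)=1$. Let $m>n$, let $b_m\in\cC_m$ be the corresponding point above $b$, and let $f$ be a $(\xi,m)$-eigenfunction. The extension $F_m(f)|F_m$ has degree $p^m$ and is totally ramified at $b_m$. So the order of $f^{p^m}$ at $b_m$ is prime to $p$, and the residue of $\alpha_m(f)$ at $b_m$ has absolute value $p^{-m}$. If $u$ is a local parameter at $b$, then the residue of $du/u$ at $b_m$ is $p^{m-n}$. Therefore $\|\alpha_m(f)\|$ tends to $p^{-n}\|du/u\|_b$ at $b_m$. For large $m$ this limit exceeds $\epsilon_m$. Since $f$ is $m$-regular near $b_m$, this contradicts \eqref{approx}.

For the second claim let $m$ be so large that $m^2p^{6-m}<p^{-2}$, and suppose that $U_m$ splits over $D(x,r)$ with $r\le p^{-4}$. We will show that $U_{m+1}$ splits over $D(x,rp^{-1/m^2})$. This suffices, because $\sum m^{-2}$ converges.

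Let $D\subset U_m$ be a component above $D(x,r)$. Let $f_m$ be a $(\xi,m)$-eigenfunction such that $g=f_m^{p^m}$ is a unit on $D$, and let $y\in U_\infty$ be a classical point above $D$. For $n>m$, use Lemma \ref{split} to choose a $(\xi,n)$-eigenfunction $f_n$ with no zeros or poles above $D_n(y,\max(\rho_n,r\rho_{n-m}))$. For every $n\ge m$ the function $f_{n+1}^{p^2}/f_n$ is then a unit on $D_{n+1}(y,r\rho_{n+1-m})$. By \eqref{step},
$$\|\alpha_{n+1}(f_{n+1})-\alpha_n(f_n)\|_y\le\frac{p^{-2n}}{r\rho_{n+1-m}}\le\frac{p^{6-2m}}{r}.$$
As $\|\alpha_n(f_n)\|_y$ tends to $N_y(\xi)=0$, we get $\|dg/g\|_y\le p^{6-m}/r$.

This holds at every classical point of $D$. So if $h$ is a coordinate centred at $x$, then $dg/g=\sum_{i\ge1}b_ih^{i-1}dh$ with $|b_i|r^i\le p^{6-m}$. On the subdisc $D'\subset D$ of radius $rp^{-1/m^2}$ we have
$$|b_ih^i/i|\le p^{6-m}\,i\,p^{-i/m^2}\le m^2p^{6-m}<p^{-2}.$$
Hence $\exp(p^{-1}\sum b_ih^i/i)$ converges on $D'$, and $g$ is a $p$-th power there. Since $f_m^{p^{m-1}}$ is a $p$-th root of $g$, the cover attached to the character $\chi_{\xi,m}^{p^{m-1}}$ splits over $D'$. Every character of $G_m/G_{m+1}$ is of this form, so $U_{m+1}$ splits over $D'$.
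\end{proof}

\section{A maximum principle for elliptic surfaces}

\begin{notn}\label{elliptic}
Fix $l\in\{5,7\}$ different from $p$ and put $e=l^2-1$, which is a multiple of $12$. In Sections 3 and 4 we assume that $E[pl]\subset E(F)$, and that $E$ is given by a Weierstrass equation over $\mathcal O(U)$ with invertible discriminant. Then $E(F_m)$ is the group of sections of an elliptic scheme over $U_m$. We choose the model in Notation \ref{geometry} so that its skeleton contains the finitely many points which $j$ maps to the Gauss point of $\mathbb P^1$.

Let $A$ be an elliptic curve over a complete algebraically closed extension of $\C_p$. It has an integral Weierstrass equation with good or multiplicative reduction, and the discriminant of such an equation satisfies $|\Delta|=\max(1,|j|)^{-1}$. Let $\widehat A$ be the kernel of reduction, with its usual parameter $z$. The formal group has height one or two. So $\widehat A$ is $p$-divisible and $\widehat A[p]\ne0$. Let $\psi_l$ be the $l$-th division polynomial. The rational function $\theta=\Delta^{e/12}/\psi_l$ on $A$ is the same for all Weierstrass equations. Put
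$$d(P)=|\theta(P)|\max(1,|j|)^{e/12}\in[0,\infty].$$
For an integral equation as above we have $d(P)=1/|\psi_l(P)|$. Here $\psi_l$ is an integral polynomial of degree $e/2$ in the first coordinate, with leading coefficient $l$. Hence
\begin{equation}\label{distance}
P\in\widehat A\iff d(P)<1,\quad\text{and in this case }d(P)=|z(P)|^e.
\end{equation}
For $P\in E(F_\infty)$ and $y\in U_\infty$ we write $d(P,y)=d(P(y))$. This is a continuous function of $y$, and it factors through $U_m$ if $P\in E(F_m)$.
\end{notn}

\begin{lemma}\label{constant}
Let $\DD$ be an open disc, let $\beta:\DD\to U$ be a morphism with image in a residue disc, and let $Q$ be a section of $\beta^*E$. If $w,w'\in\DD$ are classical points with the same image $x$, then $Q(w)-Q(w')\in\widehat E_x$.
\end{lemma}

\begin{proof}
By our choice of skeleton, either $|j|>1$ on the residue disc, or $|j|\le1$ there and the reduction of $j$ is constant.

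In the first case $\beta^*E$ is a quadratic twist of a Tate curve $\mathbb G_m/q^{\Z}$ over $\DD$. The twist is trivial, because $E[l]$ is constant and the Tate curve has a section of odd order $l$. Since $\DD$ is contractible, $Q$ lifts to a unit $u$ on $\DD$. A unit on a disc satisfies $|u(w)/u(w')-1|<1$, which is the claim.

In the second case $Q$ defines a morphism from $\DD$ to the universal elliptic curve with full level $l$ structure. This curve has a smooth model over the valuation ring of $\C_p$, whose base is finite over the $j$-line. So each point of $\DD$ reduces to a point on one of finitely many elliptic curves over $\overline{\mathbb F}_p$. The residue field of the valuation at a point of $\DD$ is $\overline{\mathbb F}_p$ or a rational function field in one variable over it. By L\"uroth's theorem the reduction is therefore a closed point. The preimages of closed points are open and $\DD$ is connected, so the reduction is constant.
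\end{proof}

\begin{lemma}\label{weight}
There are an integer $\nu\ge1$ and a non-zero $s\in\mathcal O(U)$ such that the continuous function
$$\kappa=\frac{|s|}{\|dt\|\,\max(1,|j|)^{\nu e/12}}$$
on $U$ tends to zero at every point of $S$.
\end{lemma}

\begin{proof}
Near a point of $S$ with local parameter $u$, the function $\|dt\|$ is comparable to an integral power of $|u|$. Take $s=\prod_b(j-j(b))^n$, where $b$ runs over the points of $S$ at which $j$ is finite. This is non-zero because $j$ is not constant. For large $n$ the function $\kappa$ tends to zero at these points. For large $\nu$ it also tends to zero at the poles of $j$.
\end{proof}

\begin{notn}\label{phi}
Fix $\xi\in L^*$ and put $\Phi(y)=\kappa(y)N_y(\xi)$. Let $\delta>0$, and let $c\ge1$ be so large that $\epsilon_c\sup\kappa<\delta$. By Proposition \ref{seminorm} the function $\max(\Phi,\delta)$ descends to a continuous function on $U_c$, and it is unchanged if $\xi$ is altered modulo $p^c$. So we may regard $\{\Phi>\delta\}$ as an open subset of $U_m$ for any $m\ge c$. Its closure in $U_m$ is compact, because $N_y(\xi)$ is bounded and $\kappa$ tends to zero at $S$.
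\end{notn}

\begin{thm}\label{maximum}
Let $\delta>0$ and $P\in E(F_\infty)$. Suppose that $P(y)\in\widehat E_y$ at every classical point $y$ with $\Phi(y)>\delta$. Then
$$d(P,y)^\nu\le\delta/\Phi(y)$$
at every point $y\in U_\infty$ with $\Phi(y)>\delta$.
\end{thm}

\begin{proof}
Take $c$ as above and $m\ge c$ with $P\in E(F_m)$. Let $Z$ be the closure of $\{\Phi>\delta\}$ in $U_m$. By density of the classical points, $d(P,\cdot)\le1$ on $Z$. Suppose that the maximum of $v=\max(\Phi,\delta)\,d(P,\cdot)^\nu$ on the compact set $Z$ exceeds $\delta$, and let $y$ be a point where it is attained. Then $\Phi(y)>\delta$. So $y$ is an interior point of $Z$, and $N_y(\xi)>\epsilon_c$. Choose a $(\xi,c)$-eigenfunction $f$ which is $c$-regular at $y$. By \eqref{approx}, near $y$ we have
$$v=|R|,\qquad\text{where }R=s\,\theta(P)^\nu\,\alpha_c(f)/dt\in F_m.$$

We claim that $|R|$ is constant near $y$. We may assume that $R$ is not constant, so that it is an open map from $\cC_m$ to $\mathbb P^1$. Then $R(y)$ is an interior point of the disc $\{|T|\le v(y)\}$, so it is not the boundary point of this disc. The complement of the boundary point in $\{|T|=v(y)\}$ is open, and the claim follows.

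Thus the set where $v$ is maximal is non-empty, open and compact. Since $\cC_m$ is connected, this set is all of $\cC_m$. But it is contained in $U_m\ne\cC_m$, a contradiction.
\end{proof}

\section{Iwasawa modules and elliptic logarithms}

\begin{prop}\label{finite}
Let $c\ge0$ and let $W\subset U_c$ be a finite union of affinoid domains. Put
$$\Lambda_W=\{P\in E(F_\infty):d(P,y)<1\text{ for every $y\in U_\infty$ above $W$}\}.$$
Then $\Hom(\Lambda_W,\Z_p)$ is a finitely generated $\Z_p[[G_c]]$-module.
\end{prop}

\begin{proof}
Write $H=G_c$ and $\Lambda=\Lambda_W$. By \eqref{distance}, $\Lambda$ is an $H$-stable subgroup. Call a discrete $\Fp[H]$-module \emph{cofinite} if its dual is finitely generated over $\Fp[[H]]$. This ring is Noetherian, so cofinite modules are closed under subquotients and extensions. The module $C(H,\Fp)$ of continuous functions is cofinite. The quotient $\Hom(\Lambda,\Z_p)/p$ is a closed submodule of the dual of $\Lambda/p$. By the topological Nakayama lemma it therefore suffices to prove that $\Lambda/p$ is cofinite. We use the exact sequence
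$$(E(F_\infty)/\Lambda)[p]\longrightarrow\Lambda/p\longrightarrow E(F_\infty)/p.$$

By Kummer theory and Shapiro's lemma, the last term embeds in
$$\varinjlim_mH^1(\pi_1(U_m),E[p])=H^1(\pi_1(U_c),C(H,E[p])),$$
where $\pi_1$ is the algebraic fundamental group. A cocycle is determined by its values on a finite set of topological generators of $\pi_1(U_c)$. So this module is a subquotient of a finite power of $C(H,\Fp)$, and it is cofinite.

Now consider the first term. For a non-zero $T\in E[p]$ let $W_T$ be the subset of $W$ where $d(T,\cdot)\ge1$. It is the union of the loci $|\theta(T)|\ge1$ and $|\theta(T)j^{e/12}|\ge1$ in $W$, so it is a finite union of connected affinoid domains. Let $P\in E(F_\infty)$ satisfy $pP\in\Lambda$. Since $\widehat E_y$ is $p$-divisible, we have $P(y)\in\widehat E_y+E[p]$ at every $y$ above $W$. Above $W_T$ the group $E[p]/\widehat E_y[p]$ has order $p$ and is generated by $T$. So there is a unique $i=i_T(P,y)\in\Fp$ with $d(P-iT,y)<1$.

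The function $i_T(P,\cdot)$ is locally constant on the preimage of $W_T$ in some $U_m$. It is additive and $H$-equivariant in $P$, and all these functions vanish if and only if $P\in\Lambda$. Every component of a finite \'etale cover of a connected affinoid maps onto it. So $i_T(P,\cdot)$ is determined by its restriction to the fibres over finitely many fixed points of $W_T$. The group $H$ is transitive on each of these fibres. Hence $(E(F_\infty)/\Lambda)[p]$ embeds in a finite power of $C(H,\Fp)$.
\end{proof}

\begin{lemma}\label{norms}
Let $H$ be a uniform pro-$p$ group, and let $\Lambda$ be a discrete $H$-module such that $\Hom(\Lambda,\Z_p)$ is finitely generated over $\Z_p[[H]]$. Let $\lambda$ be a homomorphism from $\Lambda$ to an ultrametric normed $\Q_p$-vector space. Suppose that $\lambda$ has bounded image and that $\|\lambda(\sigma P)\|=\|\lambda(P)\|$ for all $\sigma\in H$ and $P\in\Lambda$. Then the image in $\mathbb R/\Z$ of the set
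$$\{-\log_p\|\lambda(P)\|:P\in\Lambda,\ \lambda(P)\ne0\}$$
has countable closure. (Here $\log_p$ is the real logarithm to base $p$.)
\end{lemma}

\begin{proof}
Multiplying $\lambda$ by a power of $p$, we may assume that $\|\lambda(P)\|\le1$ for all $P$. For $0<r\le1$ put
$$M_r=\{\mu\in\Hom(\Lambda,\Z_p):|\mu(P)|\le r\|\lambda(P)\|\text{ for all }P\in\Lambda\}.$$
These are closed $H$-stable subgroups, hence $\Z_p[[H]]$-submodules, and they increase with $r$. Let $\mathcal R$ be the set of numbers in $(0,1]$ of the form $r=p^{-n}/\|\lambda(P)\|$ with $n\in\Z$. For such an $r$, the Hahn--Banach theorem over $\Q_p$ gives a linear form of norm $r$ which sends $\lambda(P)$ to $p^n$. Its composite with $\lambda$ lies in $M_r$, but in no $M_{r'}$ with $r'<r$. As $\Z_p[[H]]$ is Noetherian, $\mathcal R$ contains no infinite strictly increasing sequence. The same is then true of its closure $\overline{\mathcal R}$. So $\overline{\mathcal R}$ is well-ordered by $\ge$, and hence countable. The set in the statement lies in the image of the countable compact set $\overline{\mathcal R}\cap[1/p,1]$ under $\log_p$.
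\end{proof}

\begin{defn}\label{direction}
We call $\xi\in L^*$ a \emph{direction of growth} if there are integers $m_i\to\infty$ and elements $\xi_i\to\xi$ of $L^*$ such that each character $\chi_{\xi_i,m_i}$ occurs in $E(F_\infty)\otimes_{\Z}k$. This definition and the next lemma apply over any $k$.
\end{defn}

\begin{lemma}\label{exists}
If $E(F_\infty)$ has infinite rank, then there is a non-zero direction of growth.
\end{lemma}

\begin{proof}
For infinitely many $m\ge2$ the rank of $E(F_{2m})$ exceeds that of $E(F_{2m-2})$. For such an $m$, some character $\chi_{\xi_m,m}$ of $G_m/G_{2m}$ occurs in $E(F_{2m})\otimes k$ and is non-trivial on $G_{2m-2}$. The latter means that $\xi_m$ lies in the compact set $L^*-p^2L^*$. Any accumulation point of the $\xi_m$ has the required property.
\end{proof}

\begin{thm}\label{local}
If $\xi$ is a direction of growth, then $N_y(\xi)=0$ for every $y\in U_\infty$.
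\end{thm}

\begin{proof}
Suppose not. Then $\xi\ne0$, and there is a classical point $y_0$ with $\Phi(y_0)>0$. Put $\delta=\Phi(y_0)/4$ and take $c$ as in Notation \ref{phi}. By compactness there is a finite union $W\subset U_c$ of affinoid domains with
$$\{\Phi\ge2\delta\}\subseteq W\subseteq\{\Phi>\delta\}.$$
Let $\Lambda=\Lambda_W$. Choose a disc $D=D_c(y_0,r_0)$ with $r_0\le\rho_c$ on which $\Phi\ge3\delta$. Theorem \ref{maximum}, applied with $2\delta$ in place of $\delta$, gives
\begin{equation}\label{uniform}
d(P,y)^\nu\le2/3\qquad\text{for all $P\in\Lambda$ and all $y$ above $D$.}
\end{equation}

Let $\mathcal Y$ be the set of classical points of $U_\infty$ above $D$. It is stable under $G_c$. For $P\in\Lambda$ and $y\in\mathcal Y$, let $\lambda(P)(y)\in\C_p$ be the logarithm of $P(y)\in\widehat E_y$ with respect to the invariant differential of our Weierstrass equation over $U$. On $D$ this differential differs from those of the integral equations in Notation \ref{elliptic} by factors of constant absolute value. The coefficient of $z^n$ in the logarithm of an integral equation has absolute value at most $n$. So by \eqref{distance} and \eqref{uniform}, $\lambda$ is a homomorphism with bounded image from $\Lambda$ to the space of bounded functions on $\mathcal Y$ with the supremum norm. The norm of $\lambda(P)$ is invariant under $G_c$. By Proposition \ref{finite} and Lemma \ref{norms}, the finite values of $-\log_p\|\lambda(P)\|$ lie modulo $\Z$ in a countable compact set $\Sigma\subset\mathbb R/\Z$.

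We need two further properties of $\lambda$. First, $\lambda(P)$ is an analytic function on the preimage of $D$ in any finite layer over $U_c$ on which $P$ is defined. Indeed, by \eqref{uniform} some multiple $p^nP$ is uniformly so close to zero above $D$ that the formal logarithm of our equation converges at it, and $\lambda(P)=p^{-n}\lambda(p^nP)$. Second, if $\lambda(P)=0$, then $P$ has torsion values at uncountably many points of an algebraic curve, so $P$ is torsion.

Now let $a\ge1$, and put $n=(p-1)p^{a-1}$ and $\eta=\delta/\sup\kappa$. Since $\xi$ is a non-zero direction of growth, there are arbitrarily large $m$ for which a character $\chi=\chi_{\xi',m}$ of order at least $p^a$ occurs in $E(F_\infty)\otimes\C_p$, with $\xi'\equiv\xi$ modulo $p^c$. We take $m\ge c$ so large that $\rho_m\le r_0$ and that Proposition \ref{rotation} applies to $a$ and $\eta$. At every classical $y$ with $\Phi(y)>\delta$ we have $N_y(\xi')=N_y(\xi)>\eta$. So that proposition gives a morphism $\beta_y:\DD_a\to U_\chi$.

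Choose $\sigma\in G_m$ with $\chi(\sigma)=\zeta_a$ and put $\tau=\sigma^{p^{a-1}}$. As $\chi$ occurs and $\chi(\tau)=\zeta_1\ne1$, there is a $Q\in E(F_\chi)$ such that $P=\tau Q-Q$ is not torsion. At every classical $y$ with $\Phi(y)>\delta$ we have
$$P(y)=Q(\beta_y(\zeta_1))-Q(\beta_y(1))\in\widehat E_y$$
by Lemma \ref{constant}. Hence $P\in\Lambda$ by Theorem \ref{maximum}.

Let $P'\in\Lambda\cap E(F_\chi)$ and $y\in\mathcal Y$. The image of $\beta_y$ lies above $D$, because $\rho_m\le r_0$. So $\lambda(P')\circ\beta_y$ is an analytic function on $\DD_a$ bounded by $\|\lambda(P')\|$. The difference of its values at $\zeta_a$ and at $1$ is $\lambda(\sigma P'-P')(y)$. The Schwarz lemma therefore gives
\begin{equation}\label{schwarz}
\|\lambda(\sigma P'-P')\|\le\frac{|\zeta_a-1|}{|\zeta_{a+1}-1|}\,\|\lambda(P')\|\le p^{-1/(2n)}\|\lambda(P')\|.
\end{equation}

The point $P$ is killed by $1+\tau+\dots+\tau^{p-1}$, so $\Z[\sigma]P$ is a module over $\Z[\zeta_a]$, with $\zeta_a$ acting as $\sigma$. Elements of $\Z[\sigma]$ do not increase $\|\lambda(\cdot)\|$, so the units of $\Z[\zeta_a]$ preserve it on this module. Moreover $(\zeta_a-1)^n$ is $p$ times a unit. Put $v_i=-\log_p\|\lambda((\sigma-1)^iP)\|$. Then $v_0$ is finite, and with \eqref{schwarz} we get
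$$v_n=v_0+1,\qquad v_{i+1}-v_i\ge\frac1{2n}\quad(0\le i<n).$$
Thus $\Sigma$ contains $n$ points at mutual distances at least $1/(2n)$. So its $1/(4n)$-neighbourhood has Lebesgue measure at least $1/2$. Letting $a$ tend to infinity, we find that the compact set $\Sigma$ has measure at least $1/2$. This is impossible, because $\Sigma$ is countable.
\end{proof}

\section{Rank bounds and $p$-adic Hodge theory}

We return to the setting of the introduction. We may always replace $F$ by a finite extension $F'$ and $F_\infty$ by $F'F_\infty$. This preserves $\fg$ and the hypotheses of Theorems \ref{main} and \ref{conditional}, and it does not decrease the rank. In particular we assume that the finitely many abelian varieties which occur in the hypothesis of Theorem \ref{main} satisfy the definition of abelian type with $F'=F$.

\begin{lemma}\label{specialise}
It suffices to prove the finiteness of the rank in Theorems \ref{main} and \ref{conditional} when $k=\overline\Q$.
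\end{lemma}

\begin{proof}
Shrink $U$ so that $E$ and the abelian varieties above have good reduction on it. Spread these data out over a smooth $\Q$-algebra $R\subset k$, in such a way that $U$ extends to the complement of a finite \'etale divisor in a smooth projective $R$-curve. In the arithmetic case we let the fraction field $k_0$ of $R$ be a field as in the definition. Choose a closed point of $\operatorname{Spec}R$ such that $j$ is non-constant on the fibre above it. A regular system of parameters defines a valuation of $k_0$ centred at this point and with the same residue field $k_1$. Extend it to a valuation of $k$ with residue field $\overline\Q$, and let $\mathcal O$ be its valuation ring. This ring is strictly henselian.

By \cite[Exp.\ XIII]{SGA}, the generic and the special fibre of $U_{\mathcal O}$ have the same fundamental group as $U_{\mathcal O}$, and the same inertia subgroups. So the tower specialises to a tower over $\overline\Q$ with the same group $G$. Ramified quotients stay ramified, and quotients of abelian type stay of abelian type. An arithmetic tower stays arithmetic, because the decomposition group of our valuation in $\Gal(\overline{k_0}|k_0)$ maps onto $\Gal(\overline\Q|k_1)$, compatibly with the outer actions on the fundamental group.

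Let $U'$ be a finite layer of the tower and let $P$ be a section of $E$ over it. By resolution of singularities there is a smooth $\Q$-algebra $R'$, with $R\subseteq R'\subseteq\mathcal O$, such that the finite \'etale cover $U'$ is defined over $R'$ and $P$ is defined over its fraction field. A rational section of an abelian scheme over a regular base is everywhere defined \cite[8.4]{BLR}. So $P$ can be specialised. If it specialises to zero, then its Kummer class in $H^1(\pi_1(U'),E[n])$ vanishes for every $n$, and $P=0$ by the Lang--N\'eron theorem. Hence specialisation does not decrease the rank.
\end{proof}

\begin{notn}
Let $K$ be a finite extension of $\Q_p$. The Sen operator of a $p$-adic representation $V$ of $\Gal(\overline K|K)$ is an endomorphism of $V\otimes\C_p$. It is functorial, it is compatible with tensor products in the manner of a Lie algebra element, and it is unchanged by finite extensions of $K$. It vanishes if and only if inertia has finite image \cite{Sen}.

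Let $X$ be a smooth rigid variety over $K$ and let $K'$ be the completion of $K(\mu_{p^\infty})$. By \cite[Theorem 2.1]{LZ} there is a left exact tensor functor $\mathbb L\mapsto(\mathcal H(\mathbb L),\vartheta_{\mathbb L})$ from $\Q_p$-local systems on $X$ to Higgs bundles of the same rank on $X_{K'}$, and it commutes with pull-back. If $X$ is proper and $\mathbb L$ has a lattice, then the space of global sections of $\mathcal H(\mathbb L)$ killed by $\vartheta_{\mathbb L}$ has the same dimension as $H^0(X_{\overline K},\mathbb L)$. By \cite[Section 3]{Sh} there is a global endomorphism $\phi_{\mathbb L}$ of the vector bundle $\mathcal H(\mathbb L)$ whose fibre at any $x\in X(K)$ gives the Sen operator of $\mathbb L_x$.
\end{notn}

\begin{prop}\label{sen}
Let $X$ be a geometrically connected smooth projective curve over $K$, and let $\mathbb L$ be the local system attached to a $p$-adic representation of $\pi_1(X)$. Suppose that the finite covers of $X_{\C_p}$ cut out by $\mathbb L$ all split over one disc. Then at every closed point $x$ the Sen operator of $\mathbb L_x$ commutes with the geometric monodromy group.
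\end{prop}

\begin{proof}
After shrinking the disc and enlarging $K$, we may assume that $x$, the disc and its centre are defined over $K$. The restriction of $\mathbb L$ to the disc is then pulled back from $K$. So $\vartheta_{\mathbb L}$ vanishes on the disc, and hence everywhere. Let $\mathbb M=\End(\mathbb L)$, and let $\mathbb M_0\subseteq\mathbb M$ be the pull-back of $H^0(X_{\overline K},\mathbb M)$. Both local systems have zero Higgs field. Comparing dimensions, we see that every global section of $\mathcal H(\mathbb M)$ is a section of $\mathcal H(\mathbb M_0)$. This applies to $\phi_{\mathbb L}$. So the Sen operator at $x$ lies in $(\mathbb M_0)_x\otimes\C_p$.
\end{proof}

\begin{defn}
From now on $k=\overline\Q$. After a finite extension of $F$ we assume that $G$ is small and that $E[pl]\subset E(F)$. We choose $U$, $t$ and a Weierstrass equation over $\overline\Q$ as in Notations \ref{geometry} and \ref{elliptic}. We call a Lie tower over $F$ \emph{locally split} if it is everywhere unramified and if, for every embedding $\iota:\overline\Q\to\C_p$, every classical point of $U\otimes_\iota\C_p$ is the centre of a disc over which all its finite layers split. This property passes to subtowers and to finite composita. It also passes to the Galois conjugates of the tower over any number field of definition of $U$.
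\end{defn}

\begin{thm}\label{dichotomy}
If $E(F_\infty)$ has infinite rank, then $\fg$ has a simple quotient whose subtower is locally split.
\end{thm}

\begin{proof}
Let $\Xi\subseteq L^*$ be the set of those $\xi$ for which $N_y(\xi)=0$ for every embedding $\iota$ and every $y$. By Proposition \ref{seminorm} it is a saturated $G$-stable submodule. A direction of growth remains one after base change along $\iota$. So $\Xi\ne0$ by Lemma \ref{exists} and Theorem \ref{local}. The annihilator $I$ of $\Xi$ is a proper saturated ideal of $L$, and $\Xi=(L/I)^*$. By Proposition \ref{seminorm}$(iii)$ and Proposition \ref{vanishing}, the subtower attached to $L/I$ is locally split. Its Lie algebra has a quotient which is either simple or one-dimensional. It remains to show that there is no locally split $\Z_p$-extension.

Such an extension would give a non-zero linear form on the rational Tate module $V_pJ$ of the Jacobian of $\cC$. Let $k_0$ be a number field over which $\cC$, $U$ and a point $x\in U$ are defined. The Galois conjugates of the linear form define a non-zero quotient representation $V$ of $V_pJ$. The abelian tower attached to $V$ is the compositum of finitely many conjugates of our $\Z_p$-extension, so it is locally split. The point $x$ gives a decomposition
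$$\pi_1(\cC_{k_0})=\pi_1(\cC)\rtimes\Gal(\overline\Q|k_0).$$
This group acts on $V$ by affine transformations, the first factor acting by translations. Hence it acts linearly on $V\oplus\Q_p$. At a place above $p$, the Sen operator of this representation at $x$ is $\Theta\oplus0$, where $\Theta$ is the Sen operator of $V$. By Proposition \ref{sen} it commutes with the translations, and so $\Theta=0$. Thus the character $\det V$ is finitely ramified at all places above $p$, and by class field theory it has finite order. This is impossible, since at a place of good reduction with residue field of order $q$ prime to $p$, the eigenvalues of the Frobenius on $V_pJ$ have complex absolute value $\sqrt q$.
\end{proof}

\begin{lemma}\label{zero}
Let $\fs$ be a simple quotient of $\fg$ whose subtower is locally split. Suppose that the adjoint action of $\pi_1(U)$ on $\fs$ extends to a continuous action of $\pi_1(U_{k_0})$ by Lie algebra automorphisms, for some number field $k_0$. Then this action factors through $\pi_1(\cC_{k_0})$. At every closed point of $\cC_{k_0}$, and every place of its residue field above $p$, the Sen operator of $\fs$ is zero.
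\end{lemma}

\begin{proof}
The first claim holds because the subtower is everywhere unramified. The Sen operator $\Theta$ is a derivation of $\fs\otimes\C_p$. By Proposition \ref{sen} we have $\ad(\Theta Y)=[\Theta,\ad Y]=0$ for all $Y\in\fs$. As $\fs$ has trivial centre, $\Theta=0$.
\end{proof}

\begin{prop}\label{abelian}
The subtower of a simple quotient $\fs$ of abelian type is not locally split.
\end{prop}

\begin{proof}
Suppose that it is. Let $A$ be the corresponding abelian variety. We may shrink $U$ so that $A$ has good reduction on it. Fix $\overline\Q\subset\C$ and $x\in U(\overline\Q)$, and put $V=H_1(A_x(\C),\Q)$. Let $\fm\subseteq\End(V)$ be the Lie algebra of the Zariski closure of the topological monodromy group. It is semisimple and it underlies a subvariation of Hodge structure (see \cite[4.2]{De1} and \cite{An}). So the Mumford--Tate group $M$ of $A_x$ normalises $\fm$. Being connected, $M$ preserves every ideal of $\fm$ over any extension field. Since $\fm$ is semisimple, $\fm\otimes\Q_p$ is the Lie algebra of $\Gal(F(A[p^\infty])|F)$. We may thus identify $\fs$, as a representation of $\pi_1(U)$, with a simple ideal of $\fm\otimes\Q_p$.

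Let $k_0$ be a number field over which $U$, $A$ and $x$ are defined. Its Galois group permutes the simple ideals of $\fm\otimes\Q_p$, and after enlarging $k_0$ it preserves $\fs$. Let $\iota:\C\to\C_p$ be a field isomorphism, and let $\Theta_\iota\in\End(V\otimes\C_p)$ be the Sen operator of $V_pA_x$ at the place defined by $\iota$. By Lemma \ref{zero}, $\Theta_\iota$ centralises $\fs\otimes\C_p$.

Let $\varpi\in\End(V\otimes\C)$ be the Hodge projector onto $V^{-1,0}$. Let $V'$ be the graded space of the de Rham homology of $A_x$ over $\overline\Q$ for its Hodge filtration. The Hodge decomposition, transported by $\iota$, identifies $V\otimes\C_p$ with $V'\otimes_\iota\C_p$. The Hodge--Tate decomposition gives a second such identification. By Deligne \cite{De2} every Hodge tensor on $A_x$ has a de Rham component defined over $\overline\Q$. By the theorem of Blasius and Wintenberger \cite[Theorem 0.3]{Bl}, the $p$-adic comparison isomorphism takes the tensor to this component. So the two identifications agree on all Hodge tensors of weight zero, and they differ by an element of $M(\C_p)$. It follows that $\iota(\varpi)$ is conjugate under $M(\C_p)$ to $\pm\Theta_\iota$, the sign depending on conventions. Hence $\iota(\varpi)$ centralises $\fs\otimes\C_p$.

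This holds for every $\iota$. So $\varpi$ centralises the sum of all the ideals $\iota^{-1}(\fs\otimes\C_p)$ of $\fm\otimes\C$. This sum is stable under $\operatorname{Aut}(\C)$, so it equals $\fn\otimes\C$ for a non-zero ideal $\fn$ of $\fm$. On a finite \'etale cover of $U$, the ideal $\fn$ underlies a polarisable variation of Hodge structure with a lattice. This variation has type $(0,0)$, because it has this type at $x$. Its monodromy is therefore finite. So $[\fm,\fn]=0$, which contradicts the semisimplicity of $\fm$.
\end{proof}

\begin{lemma}\label{torsion}
Let $k$ and the Lie tower be arbitrary. If $E(F_\infty)$ has finite rank and does not contain $E[p^\infty]$, then it is finitely generated.
\end{lemma}

\begin{proof}
Since $j$ is not constant, the image $\Pi$ of the absolute Galois group of $F$ acting on the torsion of $E$ is open in $\mathrm{SL}_2(\widehat\Z)$. In particular $V_pE$ is irreducible. Its vectors fixed by the absolute Galois group of $F_\infty$ form a proper subrepresentation, which is thus zero. So the $p$-primary torsion of $E(F_\infty)$ is finite.

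To bound the remaining torsion we may enlarge $F$. So we may assume that $G$ is pro-$p$ and that $\Pi=\prod_q\Pi_q$, where each $\Pi_q$ is either pro-$q$ or the perfect group $\mathrm{SL}_2(\Z_q)$ with $q\ge5$. For $q\ne p$ the group $\Pi_q$ has no non-trivial pro-$p$ quotient, so it lies in the image of the absolute Galois group of $F_\infty$. Hence the torsion subgroup of $E(F_\infty)$ is finite, say of order $n$.

Let $F'$ be a finite layer over which the rank is attained. For $P\in E(F_\infty)$ and $\sigma\in\Gal(F_\infty|F')$ the point $\sigma P-P$ is torsion. So $nE(F_\infty)\subseteq E(F')$, and the claim follows from the Lang--N\'eron theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{specialise} and \ref{torsion} we need only show that the rank is finite when $k=\overline\Q$. If it is not, Theorem \ref{dichotomy} gives a simple quotient $\fs$ of $\fg$ with locally split subtower. This subtower is everywhere unramified, so $\fs$ is not ramified. By Proposition \ref{abelian}, $\fs$ is not of abelian type either. This contradicts the hypothesis.
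\end{proof}

\begin{proof}[Proof of Theorem \ref{conditional}]
As before we may take $k=\overline\Q$, and we must exclude a simple quotient $\fs$ with locally split subtower. The tower is arithmetic, so for some number field $k_0$ the group $\pi_1(U_{k_0})$ acts on $\fg$ by conjugation. After enlarging $k_0$ it acts on $\fs$. By Lemma \ref{zero} we obtain a representation of $\pi_1(\cC_{k_0})$, whose image $\Gamma$ is an infinite compact $p$-adic Lie group. The Frattini subgroup of $\Gamma$ is open. By Hilbert's irreducibility theorem there is therefore a closed point $x$ such that the absolute Galois group of $k_0(x)$ maps onto $\Gamma$ (see \cite[10.6]{Se}).

By Lemma \ref{zero} this Galois representation is finitely ramified at all places above $p$. At a place not above $p$ where $\cC$ has good reduction, inertia acts trivially on the maximal pro-$p$ quotient of $\pi_1(\cC,x)$, by \cite[Exp.\ X]{SGA}. It therefore acts trivially on the Galois group of the subtower, and on its Lie algebra $\fs$. So the representation is unramified almost everywhere. The unramified Fontaine--Mazur conjecture now says that $\Gamma$ is finite, a contradiction.
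\end{proof}

\end{document}
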